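\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The density of sets of uniform convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42A55, 43A46, 46B09, 46B15}
\keywords{Set of uniform convergence, basic sequence, random signs.}

\begin{abstract}
We study how many characters can form a basic sequence in the uniform norm. We prove that a set of uniform convergence has at most $\exp(C(\log N)^{2/3})$ elements in $[-N,N]$. Hence no such set has polynomial growth, and reordering the frequencies does not help. We also construct one with at least $\exp(c(\log N/\log\log N)^{1/3})$ elements in $[1,N]$ for all large $N$.
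\end{abstract}
\maketitle

\section{Introduction}

A set $\Lambda\subset\Z$ is a \emph{set of uniform convergence} (a UC set) when every continuous function on the circle with spectrum in $\Lambda$ has a uniformly convergent Fourier series. Equivalently, the exponentials with frequencies in $\Lambda$, listed by increasing modulus of the frequency, form a basic sequence in $C(\T)$. This sequence is unconditional exactly when $\Lambda$ is a Sidon set, and in that case it is classical that
$$
|\Lambda\cap[-N,N]|\le C\log N.
$$
The subject of this paper is what remains of this estimate for conditional sequences.

The question goes back to P. L. Ul'yanov \cite{Ul}, who asked whether sequences of powers, such as the squares, are UC sets. K. I. Oskolkov \cite{Os} and G. I. Arkhipov and Oskolkov \cite{AO} proved that the values of a polynomial never form a UC set, by means of estimates for Weyl sums. B. S. Kashin and L. Tzafriri \cite{KT} showed that random sets of more than logarithmic density fail as well. These results left open the general problem (see \cite{AO,KT}): can a UC set $\{\lambda_1<\lambda_2<\cdots\}$ of positive integers have polynomial growth, $\lambda_m=O(m^a)$?

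For arbitrary UC sets, the best upper estimate we know comes from the theorem of J. Fournier and L. Pigno \cite{FP} that they contain no parallelepipeds of arbitrarily large dimension. Together with Szemer\'edi's cube lemma, this bounds the counting function by $O(N^{1-c})$, with $c>0$ depending on the set. In the other direction, A. Fig\`a-Talamanca \cite{FT} found UC sets which are not Sidon, and sums of lacunary sequences give examples with $(\log N)^d$ elements up to $N$ for each fixed $d$ \cite{Pe}. We know of no earlier example reaching $\exp((\log N)^a)$ for some $a>0$.

We answer the question on polynomial growth in the negative. If $M$ characters of a finite abelian group $G$ have basis constant $K$ in $\ell_\infty(G)$, in some order, then
$$
(\log M)^{3/2}\le CK^7\log|G|
$$
with $C$ absolute (Theorem \ref{main}). Consequently a UC set has at most $\exp(C_\Lambda(\log N)^{2/3})$ points in any arithmetic progression of length $N$ (Corollary \ref{mesh}). No arithmetic information about the set is needed.

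We take the general theme of averaging over signs from the study of random unconditionality by J. Lopez-Abad and P. Tradacete \cite{LT}, which builds on \cite{BKPS}. They show that control of a typical choice of signs on block sequences can replace unconditionality, for instance in James' theorem. A basic sequence only allows us to change all the signs on one side of a cut. However, if the cut is chosen at random among $2^n$ terms, the other terms split into $n$ dyadic blocks, and the sides on which these blocks fall are independent random signs. This much randomness turns out to be enough. Averaging over the cut is familiar from the work of A. M. Olevskii and S. V. Bochkarev on Lebesgue functions \cite{Ol,Bo}. We combine it with a growth argument for sets of large Fourier coefficients, related in spirit to the one in \cite{BGK}.

Our construction resembles one in \cite{LT}, which puts balanced signs into the coding of B. Maurey and H. P. Rosenthal \cite{MR}, so that functionals vanish on the blocks they should ignore. With independent signs, such a coding gives a UC set with at least $\exp(c(\log N/\log\log N)^{1/3})$ elements up to $N$ (Theorem \ref{example}). So the logarithm of the largest possible counting function lies between two powers of $\log N$. We do not determine the optimal power.

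We write $\T=\mathbb R/\Z$ and $e_\lambda(t)=e^{2\pi i\lambda t}$, and $C_\Lambda$ for the space of continuous functions with spectrum in $\Lambda$. Functions carry the supremum norm. No theorem of \cite{LT} is needed in the proofs. Besides standard facts on Fourier series \cite{Zy} and optional stopping, we use the Azuma--Hoeffding inequality: real martingale differences $X_1,\dots,X_m$ with $|X_i|\le a$ satisfy
\begin{equation}\label{azuma}
\P\Big(\sum_iX_i\le -t\Big)\le\exp\Big(-\frac{t^2}{2ma^2}\Big)\qquad(t>0).
\end{equation}

\section{Basic sequences of characters}

\subsection{Definition and basic properties}

\begin{definition}
The \emph{basis constant} of a sequence $(\gamma_i)$ of distinct characters of a compact abelian group is the least $K\in[1,\infty]$ such that
$$
\Big\|\sum_{i\le m}a_i\gamma_i\Big\|\le K\Big\|\sum_{i\le m'}a_i\gamma_i\Big\|
$$
for all $m\le m'$ and all complex scalars $(a_i)$.
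\end{definition}

Passing to a subsequence does not increase this constant. By the theorems of Fej\'er and Banach--Steinhaus, $\Lambda$ is a UC set if and only if the symmetric partial sum operators are uniformly bounded on $C_\Lambda$. Since a single term has norm at most that of the function, this happens if and only if $(e_\lambda)_{\lambda\in\Lambda}$, ordered by increasing $|\lambda|$, has finite basis constant.

\begin{proposition}\label{discrete}
Let $\Lambda\subset[-N,N]$, $N\ge1$. If $(e_\lambda)_{\lambda\in\Lambda}$ has basis constant $K$ in some order, then the restrictions to the subgroup $G\subset\T$ of order $8N$ are distinct and have basis constant at most $2K$ in the same order.
\end{proposition}

\begin{proof}
The frequencies are distinct modulo $8N$. For $F\in C_\Lambda$, Bernstein's inequality gives $\|F'\|\le2\pi N\|F\|$. Every point of $\T$ is within $1/(16N)$ of $G$, so $\max_G|F|\ge(1-\pi/8)\|F\|\ge\|F\|/2$.
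\end{proof}

\subsection{Random cuts}\label{cuts}

Let $G$ be a finite abelian group, written additively. Consider $2^n$ distinct characters $(\gamma_\eta)_{\eta\in\{0,1\}^n}$ of $G$, with basis constant at most $K$ in the lexicographic order. We write $\eta|j$ for the string of the first $j$ digits of $\eta$. For a string $u$ of length at most $n$, let $f_u$ be the average of the $\gamma_\eta$ with $\eta$ extending $u$. Once $\eta$ is given, we abbreviate
$$
f_j=f_{\eta|j},\qquad d_j=f_j-f_{j-1}.
$$
When $\eta$ is uniformly distributed and $z\in G$ is fixed, $(f_j(z))_j$ is a dyadic martingale bounded by $1$. Changing the digit $\eta_j$ changes the sign of $d_j(z)$, and $|d_j(z)|\le1$.

The basis constant enters the proof only through the following lemma. It says that a random translation, depending on $\eta$ but not on $z$, makes this martingale oscillate along $\eta$.

\begin{lemma}\label{osc}
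For every $\eta$ there is a probability measure $\rho_\eta$ on $G$ such that, whenever $z\in G$, $1\le j<n$ and $\eta_j\ne\eta_{j+1}$,
$$
|f_j(z)|\le4K\int\big(|d_j(z+x)|+|d_{j+1}(z+x)|\big)\,d\rho_\eta(x).
$$
\end{lemma}

\begin{proof}
The functional $\sum_\zeta a_\zeta\gamma_\zeta\mapsto\sum_{\zeta\le\eta}a_\zeta$ is the value at $0$ of a partial sum, so it has norm at most $K$. By the Hahn--Banach theorem there is $\mu:G\to\mathbb C$ with $\|\mu\|_1\le K$ and
\begin{equation}\label{cut}
\sum_x\mu(x)\gamma_\zeta(z+x)=\one_{\zeta\le\eta}\,\gamma_\zeta(z)\qquad\text{for all }\zeta\text{ and }z.
\end{equation}
Let $\rho_\eta$ be the normalization of $|\mu|$ plus a unit mass at $0$.

Consider the two strings obtained by changing the last digit of $\eta|j$ and of $\eta|(j+1)$. The corresponding averages are $f_j-2d_j$ and $f_j-d_{j+1}$. Since $\eta_j\neq\eta_{j+1}$, one of them, say $F$, involves only characters before $\gamma_\eta$, and the other, $F'$, only characters after it. With $D=|d_j|+|d_{j+1}|$, we have $|F-F'|\le2D$ and $|f_j-F|\le2D$ pointwise. By \eqref{cut}, $F(z)=\sum_x\mu(x)(F-F')(z+x)$. Therefore
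$$
|f_j(z)|\le2D(z)+2\sum_x|\mu(x)|D(z+x)\le2(1+K)\int D(z+x)\,d\rho_\eta(x).\qedhere
$$
\end{proof}

For a string $u$, we denote by $\rho_u$ the average of the $\rho_\eta$ with $\eta$ extending $u$.

\section{Density of basic sequences of characters}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, if $M$ distinct characters of a finite abelian group $G$ have basis constant at most $K$ in some order, then
$$
(\log M)^{3/2}\le CK^7\log|G|.
$$
\end{theorem}

The proof uses a random walk on $G$ which follows a random cut and stays at points where $|f_j|$ is not too small. When it can, the walk gives up a constant factor in $|f_j|$ in exchange for spreading its distribution by a factor exponential in $n$. In a small group this can happen only a few times. We will see that the failure to spread is incompatible with Lemma \ref{osc}.

We may assume that $M=2^n$, and we use the notation of Section \ref{cuts}. We must show that $\log|G|\ge cK^{-7}n^{3/2}$. As $|G|\ge2^n$, we may also assume that $n\ge C_0K^{14}$ for a large absolute constant $C_0$. Set
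$$
\delta=\frac1{512K},\qquad\theta=\frac{\delta^4}{6144},\qquad k=\big\lceil c_0K^{-3}\sqrt n\big\rceil,
$$
$$
L=\big\lceil k\log_2(2/\delta)\big\rceil,\qquad p=8^{-L-1},\qquad R=\Big\lceil\frac{2n}{\delta^{k+1}p}\Big\rceil.
$$
Here $c_0>0$ is a small absolute constant, chosen before $C_0$. Since $k\ge c_0n^{2/7}$, for $C_0$ large we have $\max\{4,\log n\}\le k\le2c_0K^{-3}\sqrt n$. Then $L$, $\log R$ and $\log(1/(\delta^{k+1}p))$ are all $O(Kk)$, with absolute implied constants. Moreover $(Kk)^2\le4c_0^2K^{-4}n$, while $\theta$ is an absolute multiple of $K^{-4}$. Thus, for $c_0$ small enough,
\begin{equation}\label{par}
(2n(R+1)+1)^L\le e^{\theta n},\qquad8(L+1)\le\delta^2n,\qquad4ne^{-\theta n}\le\delta^{k+1}p.
\end{equation}
It suffices to obtain a contradiction from the assumption
\begin{equation}\label{small}
|G|\le e^{k\theta n/2}.
\end{equation}

\subsection{The walk}

Let $\eta$ be uniform on $\{0,1\}^n$. Attach to each nonempty string $u$ of length at most $n$ random elements $x_{u,1},\dots,x_{u,R}$ of $G$ with law $\rho_u$. These \emph{samples} are independent of each other and of $\eta$. Put $x_{j,r}=x_{\eta|j,r}$ and $x_{j,0}=0$. Let $\F_j$ be generated by $\eta|j$ and the $x_{i,r}$ with $i\le j$. Note that $\eta_{j+1}$ is independent of $\F_j$.

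At time $j$ the walk is either dead, or alive with a position $z_j\in G$ and a \emph{record} $\alpha_j$. The record lists the moves made so far. Each entry consists of the time of the move, its kind (\emph{raising} or \emph{spreading}), and an index $r\in\{0,\dots,R\}$. For a record $\alpha$ with $h$ raising moves and $g$ spreading moves, write
$$
g(\alpha)=g,\qquad B(\alpha)=2^h\delta^g,
$$
and put $B_j=B(\alpha_j)$. The walk starts alive, at $z_0=0$, with the empty record.

We define the steps by recursion on $j$. Once the first $j$ steps are defined, for $u$ of length $j$ we let
$$
\nu_{u,\alpha}(z)=\P\big(\text{alive at time }j,\ \alpha_j=\alpha,\ z_j=z\ \big|\ \eta|j=u\big).
$$
For a nonempty string $u$, let $u^-$ be $u$ without its last digit. Call $w\in G$ \emph{heavy for} $(u,\alpha)$ if
$$
(\nu_{u^-,\alpha}*\rho_u)(w)>e^{-(g(\alpha)+1)\theta n}.
$$
The convolution has total mass at most $1$, so there are at most $e^{(g(\alpha)+1)\theta n}$ such points.

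Suppose that the walk is alive at time $j-1$, with position $z$ and record $\alpha$, and let $B=B(\alpha)$. Call $y\in G$ \emph{eligible at time} $j$ if at least one of the following holds:
\begin{enumerate}
\item[(R)] $|f_j(z+y)|\ge2B$;
\item[(S)] $g(\alpha)<k$, $|f_j(z+y)|\ge\delta B$, and $z+y$ is not heavy for $(\eta|j,\alpha)$.
\end{enumerate}
The $j$-th step is given by the first of these rules which applies.
\begin{enumerate}
\item If $|f_j(z)|\ge2B$, make a raising move with index $0$, and put $z_j=z$.
\item If one of $x_{j,1},\dots,x_{j,R}$ is eligible, take the first one, $x_{j,r}$, and put $z_j=z+x_{j,r}$. This move has index $r$. It is raising if (R) holds, and spreading otherwise.
\item If $|f_j(z)|\ge B/2$, make no move: $z_j=z$ and $\alpha_j=\alpha$.
\item Otherwise make no move, and the walk dies. A dead walk stays dead.
\end{enumerate}

At time $0$ and after each move we have $|f_j(z_j)|\ge B_j$. In particular $B_j\le1$. There are at most $k$ spreading moves, hence at most $k\log_2(1/\delta)$ raising moves, and at most $L$ moves in all. By \eqref{par}, there are at most $e^{\theta n}$ possible records. As long as the walk is alive,
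\begin{equation}\label{alive}
\delta^k\le B_j\le1,\qquad|f_j(z_j)|\ge B_j/2.
\end{equation}

\begin{lemma}\label{survive}
The walk is alive at time $n$ with probability at least $p$.
\end{lemma}

\begin{proof}
Let $j_0$ be $0$ or the time of a move, and condition on $\F_{j_0}$. Put $B=B_{j_0}$ and $Z_j=f_j(z_{j_0})$ for $j\ge j_0$. This is a martingale with $|Z_{j_0}|\ge B$. Let $\tau$ be the first $j\ge j_0$ such that $j=n$, or $|Z_j|<B/2$, or one of the two possible values of $Z_{j+1}$ has modulus at least $2B$.

If $\tau=j_0$, then $|Z_\tau|\ge B$. Otherwise $|Z_\tau|<2B$, and optional stopping gives
$$
B\le|\E Z_\tau|\le B/2+2B\,\P(|Z_\tau|\ge B/2).
$$
In both cases $|Z_\tau|\ge B/2$ with probability at least $1/4$. Hence, with probability at least $1/8$, we have $|Z_j|\ge B/2$ for $j_0\le j\le\tau$, and either $\tau=n$ or $|Z_{\tau+1}|\ge2B$. On this event the walk makes another move or reaches time $n$ alive. There are at most $L$ moves, so backward induction on the number of moves gives the bound $8^{-L-1}$.
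\end{proof}

\begin{lemma}\label{spread}
For all $u$, $\alpha$ and $z$ we have $\nu_{u,\alpha}(z)\le e^{-g(\alpha)\theta n}$. Consequently,
$$
\P\big(\text{alive at time }n,\ g(\alpha_n)=k\big)\le e^{-\theta n}.
$$
\end{lemma}

\begin{proof}
We use induction on the length $j$ of $u$, the case $j=0$ being trivial. Let $\alpha'$ be the part of $\alpha$ before time $j$. Given $\eta|j=u$, the state at time $j-1$ is distributed according to the measures $\nu_{u^-,\,\cdot}$, and each $x_{j,r}$ with $r\ge1$ is independent of it and has law $\rho_u$.

If $\alpha$ has no move at time $j$, or one with index $0$, then $\nu_{u,\alpha}\le\nu_{u^-,\alpha'}$ and $g(\alpha)=g(\alpha')$. If it has a move at time $j$ with index $r\ge1$, then
$$
\nu_{u,\alpha}\le\nu_{u^-,\alpha'}*\rho_u\le e^{-g(\alpha')\theta n}.
$$
This settles raising moves. After a spreading move, $\nu_{u,\alpha}$ also vanishes at the points which are heavy for $(u,\alpha')$, and this gives the extra factor $e^{-\theta n}$.

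Summing over records and positions, the probability in the statement is at most $e^{\theta n}|G|e^{-k\theta n}$. Now use \eqref{small} and $k\ge4$.
\end{proof}

\subsection{Testing the walk}

Let $x$ be one more random element of $G$ which, given $\eta$ and all the samples, has law $\rho_\eta$. The walk does not use $x$. Call a time $i\in\{2,\dots,n\}$ \emph{quiet} if there is no move at time $i-1$ or at time $i$. If the walk is alive at time $n$, define for quiet $i$
$$
Y_i=\frac{|d_i(z_i+x)|}{B_i}\le\delta^{-k}.
$$
We need to discard two unlikely events.

\begin{lemma}\label{ghost}
Let $\mathcal A_1$ be the event that, for some $j$, the walk is alive at time $j-1$, it makes no move at time $j$, and $x$ is eligible at time $j$. Then $\P(\mathcal A_1)\le n/R$.
\end{lemma}

\begin{proof}
Condition on $\F_{j-1}$ and $\eta_j$. This fixes the set of eligible points, and $x,x_{j,1},\dots,x_{j,R}$ become independent with the common law $\rho_{\eta|j}$. If the eligible set has measure $q$, the probability that it contains $x$ and none of the others is $q(1-q)^R\le1/R$. Sum over $j$.
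\end{proof}

\begin{lemma}\label{heavy}
Let $\mathcal A_2$ be the event that the walk is alive at time $n$ and that, for some $j\ge1$,
\begin{enumerate}
\item[(a)] $z_{j-1}+x$ is heavy for $(\eta|j,\alpha_{j-1})$;
\item[(b)] $|f_i(z_i+x)|\le2B_i$ at every time $i\ge j$ at which there is no move;
\item[(c)] the sum of $Y_i^2$ over the quiet times $i>j$ is at least $\delta^2n$.
\end{enumerate}
Then $\P(\mathcal A_2)\le ne^{-\theta n}$.
\end{lemma}

\begin{proof}
Fix $j$, a string $u$ of length $j$, and a possible final record $\alpha$. All probabilities below are conditional on $\eta|j=u$. Let $\alpha'$ be the part of $\alpha$ before time $j$, and put $g=g(\alpha')$. We read the times of the moves, the quiet times and the numbers $B_i$ from $\alpha$, so that they are not random. Let $Q$ be the set of quiet times greater than $j$.

For $i\ge j$, let $t_i$ be the sum of the $x_{l,r}$ over the entries of $\alpha$ with time $l\in[j,i]$ and index $r$. If $\alpha_n=\alpha$, then $z_i=z_{j-1}+t_i$. For a fixed $w\in G$, let $O(w)$ be the event that (b) and (c) hold with $w+t_i$ in place of $z_i+x$. This event depends only on $\eta$ and on the samples attached to strings of length at least $j$. We claim that
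\begin{equation}\label{deviation}
\P(O(w))\le e^{-3\theta n}.
\end{equation}

Write $W_i=f_i(w+t_i)/B_i$. For $i\in Q$ we have $t_i=t_{i-1}$ and $B_i=B_{i-1}$. Hence $\Delta_i=W_i-W_{i-1}$ equals $d_i(w+t_{i-1})/B_i$, which is an $\F_{i-1}$-measurable number times the sign $(-1)^{\eta_i}$. It follows that
$$
X_i=2\operatorname{Re}\big(\overline{W_{i-1}}\Delta_i\big)\,\one_{\{|W_{i-1}|\le2,\ |\Delta_i|\le4\}}\qquad(i\in Q)
$$
are martingale differences bounded by $16$. On $O(w)$, condition (b) makes all these indicators equal to $1$, so
$$
X_i+|\Delta_i|^2=|W_i|^2-|W_{i-1}|^2\qquad(i\in Q).
$$
The set $Q$ is a union of at most $L+1$ intervals. On each of them the right-hand side telescopes to at most $4$. By (c) and \eqref{par}, on $O(w)$ we get
$$
\sum_{i\in Q}X_i\le4(L+1)-\delta^2n\le-\delta^2n/2.
$$
By \eqref{azuma} this has probability at most $\exp(-\delta^4n/2048)=e^{-3\theta n}$, proving \eqref{deviation}.

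The state at time $j-1$ is a function of the samples attached to strings of length less than $j$. It is therefore independent of $\eta$, $x$ and the remaining samples, taken together. Hence the probability that the walk survives with $\alpha_n=\alpha$ and that (a)--(c) hold for this $j$ is at most
$$
\sum_{w\text{ heavy for }(u,\alpha')}\E\big[\nu_{u^-,\alpha'}(w-x)\,\one_{O(w)}\big]
\le e^{(g+1)\theta n}\,e^{-g\theta n}\,e^{-3\theta n}=e^{-2\theta n},
$$
by Lemma \ref{spread} and \eqref{deviation}. Average over $u$, and sum over $j$ and the at most $e^{\theta n}$ records.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E\in\F_n$ be the event that the walk is alive at time $n$, that $g(\alpha_n)<k$, and that $\eta_j\ne\eta_{j+1}$ for at least $n/3$ values of $j$. The events $\{\eta_j\neq\eta_{j+1}\}$ are independent and have probability $1/2$. By \eqref{azuma}, the last requirement fails with probability at most $e^{-n/20}\le e^{-\theta n}$. Lemmas \ref{survive} and \ref{spread} and \eqref{par} give
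$$
\P(E)\ge p-2e^{-\theta n}\ge p/2.
$$
On $E$, let $Y$ be the sum of $Y_i$ over all quiet times. We estimate it in two ways.

First, on $E$ there are at least $n/3-3L-1\ge n/4$ values of $j$ such that $\eta_j\neq\eta_{j+1}$ and both $j$ and $j+1$ are quiet. For these, $z_{j+1}=z_j$ and $B_{j+1}=B_j$. Given $\F_n$, the law of $x$ is $\rho_\eta$. So Lemma \ref{osc} with $z=z_j$, together with \eqref{alive}, gives $\E(Y_j+Y_{j+1}\mid\F_n)\ge1/(8K)$. Each $Y_i$ is counted at most twice, and thus
\begin{equation}\label{lower}
\E(Y\one_E)\ge\frac n{64K}\,\P(E)=8\delta n\,\P(E).
\end{equation}

Second, suppose that $E$ occurs and $\mathcal A=\mathcal A_1\cup\mathcal A_2$ does not. At each time $i\ge1$ without a move, $x$ is not eligible. By (R), $|f_i(z_i+x)|<2B_i$ at these times, so $Y_i\le4$ for quiet $i$. Let $j\ge1$ be the first time without a move such that $|f_j(z_j+x)|\ge\delta B_j$, and put $j=n+1$ if there is none. Then $Y_i\le2\delta$ for quiet $i<j$.

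If $j\le n$, then (S) fails for $x$ although fewer than $k$ spreading moves have been made. Hence $z_{j-1}+x=z_j+x$ is heavy for $(\eta|j,\alpha_{j-1})$. So (a) and (b) of Lemma \ref{heavy} hold, and (c) must fail. By the Cauchy--Schwarz inequality, the quiet times $i>j$ contribute at most $\delta n$ to $Y$. In all cases
$$
Y\le2\delta n+4+\delta n\le4\delta n\qquad\text{on }E\setminus\mathcal A.
$$

Since $Y\le n\delta^{-k}$ on all of $E$, comparison with \eqref{lower} yields
$$
\P(\mathcal A)\ge4\delta^{k+1}\P(E)\ge2\delta^{k+1}p.
$$
But Lemmas \ref{ghost} and \ref{heavy}, the choice of $R$ and \eqref{par} give
$$
\P(\mathcal A)\le n/R+ne^{-\theta n}\le\tfrac34\,\delta^{k+1}p.
$$
This contradiction shows that \eqref{small} is false. Hence $\log|G|>k\theta n/2\ge cK^{-7}n^{3/2}$.
\end{proof}

\subsection{Consequences on the circle}

\begin{corollary}\label{mesh}
Suppose that $(e_\lambda)_{\lambda\in\Lambda}$ has basis constant $K<\infty$ in some order, as is the case for a UC set. Then every arithmetic progression $P$ of length $N\ge2$ satisfies
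$$
|\Lambda\cap P|\le\exp\big(CK^{14/3}(\log N)^{2/3}\big),
$$
where $C$ is absolute.
\end{corollary}

\begin{proof}
Translations and nonzero integer dilations of the frequencies preserve supremum norms. So we may assume that $P=\{1,\dots,N\}$. Apply Proposition \ref{discrete} and Theorem \ref{main} to $\Lambda\cap P$.
\end{proof}

In particular, any $N^\varepsilon$ or more exponentials with frequencies in $[1,N]$ have basis constant at least $c\,\varepsilon^{3/14}(\log N)^{1/14}$, whatever their order.

\begin{corollary}
Let $\Lambda=\{\lambda_1<\lambda_2<\cdots\}$ be a set of positive integers with
$$
\liminf_{m\to\infty}\frac{\log\lambda_m}{(\log m)^{3/2}}=0,
$$
for example a set of polynomial growth. For every enumeration of $\Lambda$ there is $F\in C_\Lambda$ whose Fourier series, summed in that order, has unbounded partial sums at $0$.
\end{corollary}

\begin{proof}
By Corollary \ref{mesh}, the partial sum projections on $C_\Lambda$ have unbounded norms. Each projection commutes with translations, so its norm equals that of its composition with evaluation at $0$. The Banach--Steinhaus theorem provides $F$.
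\end{proof}

\section{Dense sets of uniform convergence}

We now show that the bound in Corollary \ref{mesh} cannot be replaced by any power of $\log N$, or even by $\exp((\log N)^a)$ with $a<1/3$.

\begin{theorem}\label{example}
There are $c>0$ and a UC set $\Lambda$ of positive integers such that, for all large $N$,
$$
|\Lambda\cap[1,N]|\ge\exp\Big(c\Big(\frac{\log N}{\log\log N}\Big)^{1/3}\Big).
$$
\end{theorem}

We first code each string by a vector of signs. As in \cite{MR,LT}, each block of the vector depends on the whole preceding history, and blocks with different histories are almost orthogonal. The resulting lemma is a form of the known $O(\log^3M)$ bound for the approximate rank of the $M\times M$ triangular matrix of ones \cite{ALSV,KMR}. We include a proof.

\begin{lemma}\label{code}
Let $n\ge1$, $D=600n^2$ and $r=nD$. There are vectors $v_\eta\in\{-1,1\}^r$ and $\varphi_\zeta\in\{0,\pm1/D\}^r$, indexed by $\{0,1\}^n$, such that
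$$
\big|\langle\varphi_\zeta,v_\eta\rangle-\one_{\eta<\zeta}\big|\le\tfrac1{10}\qquad\text{for all }\eta,\zeta.
$$
\end{lemma}

\begin{proof}
Choose independent uniform vectors $\sigma_u\in\{-1,1\}^D$, one for each nonempty string of length at most $n$. Put $v_\eta=(\sigma_{\eta|1},\dots,\sigma_{\eta|n})$. If $\zeta_j=1$, let $u_j$ be $\zeta|(j-1)$ followed by $0$, and let the $j$-th block of $\varphi_\zeta$ be $\sigma_{u_j}/D$. If $\zeta_j=0$, let this block be zero.

The equality $u_j=\eta|j$ holds for exactly one $j$ if $\eta<\zeta$, and for no $j$ otherwise. Such a block contributes $1$ to the inner product. The other blocks contribute $1/D$ times a sum of at most $nD$ independent signs. By \eqref{azuma}, this exceeds $1/10$ in modulus with probability at most $2e^{-D/(200n)}=2e^{-3n}$. There are $4^n$ pairs, and $2\cdot4^ne^{-3n}<1$.
\end{proof}

Next we turn the vectors into frequencies and the functionals into points of $\T$.

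\begin{lemma}\label{block}
Let $r$ be as above, $b=20r$ and $N_n=2^nb^r$. There is a set $\Lambda_n\subset[N_n,3N_n]$ of $2^n$ integers whose exponentials, in increasing order, have basis constant at most an absolute constant $A$.
\end{lemma}

\begin{proof}
Let $m(\eta)\in\{1,\dots,2^n\}$ be the position of $\eta$ in the lexicographic order, and let $\Lambda_n$ consist of the integers
$$
\lambda_\eta=\big(2^n+m(\eta)\big)b^r+\sum_{i=1}^rv_\eta(i)\,b^{i-1}.
$$
The last sum has modulus less than $b^r/2$. So the $\lambda_\eta$ increase strictly with $\eta$ and lie in $[N_n,3N_n]$.

Fix $\zeta$. The numbers $a_i=b\varphi_\zeta(i)/2$ are integers of modulus at most $b/2$. Put $t=\sum_{i=1}^ra_ib^{-i}$. Then $b^rt$ is an integer, and for $1\le i\le r$,
$$
b^{i-1}t\equiv\frac{\varphi_\zeta(i)}2+\sum_{l>i}a_lb^{i-1-l}\pmod1,
$$
where the last sum has modulus at most $1/b$. Thus, modulo $1$, $\lambda_\eta t$ is within $r/b=1/20$ of $\frac12\langle\varphi_\zeta,v_\eta\rangle$. By Lemma \ref{code}, it is within $1/10$ of $\frac12\one_{\eta<\zeta}$.

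Fix once and for all a smooth function $\psi$ on $\T$ which is $0$ on $[-\frac1{10},\frac1{10}]$ and $1$ on $[\frac25,\frac35]$. Let $A=\sum_l|\widehat\psi(l)|\ge1$. Then $\psi(\lambda_\eta t)=\one_{\eta<\zeta}$ exactly. For $F=\sum_\eta c_\eta e_{\lambda_\eta}$ we obtain
$$
\sum_{\eta<\zeta}c_\eta e_{\lambda_\eta}=\sum_{l\in\Z}\widehat\psi(l)\,F(\cdot+lt),
$$
and the right-hand side has norm at most $A\|F\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $\Lambda=\bigcup_n\Lambda_n$. There is a de la Vall\'ee Poussin kernel of $L_1$ norm at most $3$ whose coefficients are $1$ on $[-3N_n,3N_n]$ and $0$ outside $(-6N_n,6N_n)$. Since $N_{n+1}\ge6N_n$, the projection of $C_\Lambda$ onto the first $n$ blocks has norm at most $3$. The projection onto a single block then has norm at most $6$. By Lemma \ref{block}, all the partial sum operators on $C_\Lambda$ have norm at most $3+6A$, so $\Lambda$ is a UC set.

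If $3N_n\le N<3N_{n+1}$, then $|\Lambda\cap[1,N]|\ge2^n$ and $\log N=O(n^3\log(n+1))$. This gives the stated estimate.
\end{proof}

\begin{problem}
Let $a_*$ be the infimum of the numbers $a$ such that every UC set $\Lambda$ satisfies $\log|\Lambda\cap[-N,N]|=O((\log N)^a)$. Corollary \ref{mesh} and Theorem \ref{example} give $1/3\le a_*\le2/3$. What is the value of $a_*$?
\end{problem}

\end{document}
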